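# A Dobrushin comparison theorem for quantum relative entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove approximate tensorization of quantum relative entropy for Gibbs states of weak, non-commuting interactions on an arbitrary set of sites. The constant is $1+O(\varepsilon)$, where $\varepsilon$ is the interaction strength per site. It does not depend on the number of sites, the geometry, the local dimensions, or a reference system. At high temperature we deduce size-independent complete modified logarithmic Sobolev inequalities for heat-bath, Chen–Kastoryano–Gilyén and Davies dynamics, including long-range and mean-field models.

## 1. Introduction

Let $\Lambda$ be a finite set of sites, each carrying a finite-dimensional Hilbert space. For a state $\rho$, a faithful state $\sigma$, and $i\in A\subseteq\Lambda$, put
$$D_{i|A}=D(\rho_A\|\sigma_A)-D(\rho_{A\setminus i}\|\sigma_{A\setminus i}),\qquad D_i=D_{i|\Lambda}.$$
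*Approximate tensorization* is the inequality
$$D(\rho\|\sigma)\le C\sum_{i\in\Lambda}D_i\qquad\text{for all }\rho.\tag{AT}$$
It is *complete* if it holds for joint states with any finite reference system $R$, with $\sigma$ replaced by $\sigma\otimes\rho_R$ and $R$ retained in every marginal.

For product $\sigma$, strong subadditivity gives $D_{i|A}\le D_i$, hence (AT) with $C=1$ [6]. For classical systems, Caputo–Menz–Tetali [8] and Marton [17] proved (AT) with a size-independent constant under Dobrushin-type conditions, with no assumption on the geometry. We prove the quantum counterpart.

### Previous results

See [16] for a survey. To our knowledge, the best results for non-commuting Hamiltonians are these.

* Gao, Guo and Wang [11], improving on Capel, Pérez-García and Scandi [7], proved complete (AT) for **finite-range chains** at every temperature. They deduced a complete modified logarithmic Sobolev inequality (MLSI) for the heat-bath and Chen–Kastoryano–Gilyén (CKG) dynamics on chains.
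* Chen, Ding and Lu [10] proved a size-independent MLSI, **without a reference system**, for the Gaussian CKG sampler. They treat chains, and finite-range interactions on boxes in $\mathbb Z^d$ at high temperature. Their threshold depends on $d$, the range and the local dimension.
* At high temperature, rapid mixing is known for local interactions [1, 18]. Fast and rapid mixing are known for all-to-all interactions [2, 3]. Mixing-time bounds do not by themselves give (AT) or a size-independent MLSI.

### New results

Let $\mathcal M_X$ be the operators supported on $X\subseteq\Lambda$. Let $\varphi=\bigotimes_i\varphi_i$ be a faithful product state, let $V=\sum_XV_X$ with $V_X=V_X^*\in\mathcal M_X$, and put
$$\sigma=e^{\log\varphi-V}\big/\operatorname{Tr}e^{\log\varphi-V}.$$
With $[O]_a=\max_{-a\le t\le a}\|\varphi^{-t}O\varphi^t\|$, define for all $i,j\in\Lambda$
$$W_{ij}=\sum_{X\ni i,j}3^{8|X|}[V_X]_7,\qquad \varepsilon=\max_i\sum_jW_{ij},\qquad M=W+\varepsilon I.$$
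There are **universal** constants $\varepsilon_0,C_0,c>0$, with $4C_0\varepsilon_0\le1$, such that the following three statements hold whenever $\varepsilon\le\varepsilon_0$. Write $K^\circ=\sum_{m\ge1}(C_0M)^m$.

**Theorem 1.** For every state $\rho$ and all $i\in A\subseteq\Lambda$,
$$D_{i|A}\le D_i+\sum_jK^\circ_{ij}D_j.\tag{1}$$
Consequently, complete (AT) holds with constant $1+4C_0\varepsilon$.

**Theorem 2.** The inequality
$$D\big((e^{t\mathcal L}\otimes\mathrm{id}_R)\rho\,\|\,\sigma\otimes\rho_R\big)\le e^{-\kappa t}D(\rho\|\sigma\otimes\rho_R)$$
holds for all $R$, all joint states $\rho$ and all $t\ge0$ in the following cases.

(a) $\mathcal L=\sum_i(\mathcal R_i\circ\operatorname{Tr}_i-\mathrm{id})$, where the $\mathcal R_i$ are channels with $\mathcal R_i(\operatorname{Tr}_i\sigma)=\sigma$, and $\kappa=(1+4C_0\varepsilon)^{-1}$. The Petz maps give the heat-bath dynamics.

(b) The sites are qubits, $\varphi$ is maximally mixed, $V=\beta H$, $\kappa=c$, and $\mathcal L$ is one of the generators below. Here $u$ runs over the single-site Pauli matrices, and $u=\sum_\nu u_\nu$ with $[V,u_\nu]=\nu u_\nu$.

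* The CKG generator [9], which fixes $\sigma$ and has jump operators
$$(2\pi)^{-1/4}\gamma(\lambda)^{1/2}\sum_\nu e^{-(\lambda-\nu)^2/4}u_\nu,\qquad\lambda\in\mathbb R,$$
with $\gamma(\lambda)=e^{-(\lambda+1)^2/2}$ or $e^{-\max(\lambda+1/2,0)}$.
* The Davies generator, with jump operators $\gamma(\nu)^{1/2}u_\nu$ and $\gamma(\nu)=\min(1,e^{-\nu})$ or $(1+e^\nu)^{-1}$.

**Corollary 3.** For any disjoint $A_1,A_2,A_3\subseteq\Lambda$,
$$I(A_1:A_3|A_2)_\sigma\le\sum_{i\in A_1,\,k\in A_3}K^\circ_{ik}.$$

For a $k$-body Hamiltonian $H=\sum h_X$ and maximally mixed $\varphi$, the hypothesis holds as soon as $\beta\max_i\sum_{X\ni i}\|h_X\|\le\varepsilon_0/(k3^{8k})$. Range and degree are unrestricted. Other choices of $\varphi$ cover sufficiently weak interactions with bounded on-site terms at any fixed temperature.

Theorem 1, and the complete inequalities of Theorem 2, are new already for nearest-neighbour interactions on $\mathbb Z^2$. For long-range and mean-field interactions, Theorem 2 is new even without $R$. Corollary 3 is a by-product: Kim, Yang and Lee [14] proved decay for arbitrary tripartitions for local Hamiltonians, and our bound also covers power-law interactions. We do not optimize the constants, and we do not recover the all-temperature results for chains.

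### Method

Jenčová [13] builds a Young function from the variational description of relative entropy and measures differences of states by its conjugate. She shows that the resulting spaces are unchanged when the base state is perturbed. We use a quantitative form of this scheme, with a different Young function.

First, $D_i^{1/2}$ is close to a weighted norm of a *current* $J_i$ that is linear in $\rho$. Second, the current of a marginal is a sum of partial traces of the $J_k$, multiplied by quasi-local operators. Multiplication changes the base state of the norm, and the norm is unstable under such changes. The conjugate $\Psi$ of our Young function is stable, up to errors controlled by the $D_j$ themselves.

We also use Kosaki's variational formula [15] and an expansion modelled on the high-temperature uniqueness proof for KMS states [5, §6.2]. Comparing entropy with weighted $L^2$ norms follows Gao–Rouzé [12]. The equation $J_i=0$ is the Belavkin–Staszewski recovery condition of [4]. Quasi-local errors are also absorbed into conditional entropies in [11].

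## 2. Locality

**Conventions.** We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert–Schmidt norms. The letter $C$ denotes a universal constant, and $K$ a matrix of the form $\sum_{m\ge1}(CM)^m$. Both may grow from one occurrence to the next, and $\varepsilon_0$ is chosen last. Inequalities between vectors or matrices indexed by sites are entrywise.

The matrix $K$ is symmetric, with row sums at most $C\varepsilon$. Each of $C\varepsilon I$, $CK$, $K^2$ and $\sum_{m\ge1}K^m$ is bounded by another $K$. By Cauchy–Schwarz,
$$(Kd)_i^2\le\varepsilon\sum_jK_{ij}d_j^2.\tag{2}$$
If a site $o$ has no interactions, then $K_{oj}=0$ for $j\ne o$.

Let $E_S(O)=\operatorname{Tr}_S(\varphi_SO)\otimes1_S$. Its adjoint is $E_S^*(\rho)=\varphi_S\otimes\operatorname{Tr}_S\rho$, and we abbreviate $\rho^S=E_S^*\rho$. We have
$$E_S^*(\rho^SO)=\rho^SE_S(O),\qquad E_S^*(JO')=E_S^*(J)O'\quad(O'\in\mathcal M_{S^c}).\tag{3}$$

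The $E_j$ are commuting conditional expectations. They commute with $\alpha_z^0(O)=\varphi^{-z}O\varphi^z$, so they contract $[\cdot]_a$. Let $\Pi_X=\prod_{j\in X}(1-E_j)\prod_{j\notin X}E_j$. For integers $\ell\ge1$ define a norm and a vector of seminorms:
$$N_\ell(O)=\sum_X3^{\ell|X|}[\Pi_XO]_\ell,\qquad n_\ell(O)_j=\sum_{X\ni j}3^{\ell|X|}[\Pi_XO]_\ell.$$
They increase with $\ell$, are invariant under adjoints, and decrease under each $E_j$. Also $\|O\|\le N_\ell(O)$ and $\sum_jn_\ell(O)_j\le N_{\ell+1}(O)$. Moreover,
$$N_\ell(OO')\le N_\ell(O)N_\ell(O'),\qquad n_\ell(OO')\le N_\ell(O')n_\ell(O)+N_\ell(O)n_\ell(O').\tag{4}$$
Indeed, $\Pi_Z(\Pi_XO\cdot\Pi_YO')$ vanishes unless $X\triangle Y\subseteq Z\subseteq X\cup Y$. In that case its $[\cdot]_\ell$-norm is at most $2^{|Z\cap X\cap Y|}[\Pi_XO]_\ell[\Pi_YO']_\ell$. For any $r\ge3$, summing with weights $r^{|Z|}$ gives the factor $r^{|X\triangle Y|}(1+2r)^{|X\cap Y|}\le r^{|X|+|Y|}$.

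Put $\alpha_z(O)=\sigma^{-z}O\sigma^z$.

**Lemma 2.1.** For $1\le\ell\le6$ and complex $|z|\le1$,
$$N_\ell(\alpha_zO-\alpha^0_zO)\le C\varepsilon N_{\ell+1}(O),\qquad n_\ell(\alpha_zO-\alpha^0_zO)\le Kn_{\ell+1}(O).$$
In particular, $N_\ell(\alpha_zO)\le2N_{\ell+1}(O)$ and $n_\ell(\alpha_zO)\le(1+K)n_{\ell+1}(O)$.

*Proof.* Let $N^r,n^r$ be defined like $N_\ell,n_\ell$, with $r^{|X|}$ in place of $3^{\ell|X|}$, where $3\le r\le3^7$. Let $V'=\alpha^0_\zeta V$ with $|\zeta|\le1$. Then $N^r(V'_X)\le(1+2r)^{|X|}[V'_X]_\ell\le3^{8|X|}[V_X]_7$.

The commutator $[V_X',\Pi_YO]$ is supported in $X\cup Y$ and vanishes unless $X$ meets $Y$. The sum of $N^r(V'_X)$ over such $X$ is at most $\varepsilon|Y|\le\varepsilon\delta^{-1}e^{\delta|Y|}$. The sum over those that also contain $j$ is at most $\sum_{i\in Y}W_{ij}$. Hence, for $0<\delta\le1$,
$$N^r([V',O])\le2\delta^{-1}\varepsilon N^{re^\delta}(O),\qquad n^r([V',O])\le2\delta^{-1}Mn^{re^\delta}(O).$$
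The $m$-th term of the Dyson series of $\alpha_zO$ is an integral, over a simplex of volume at most $1/m!$, of $m$ such commutators applied to $\alpha_z^0O$. Use $\delta=1/m$ at each step, starting from $r=3^\ell$. Since $(2m)^m/m!\le(2e)^m$, that term is bounded by $(2e\varepsilon)^mN_{\ell+1}(O)$ and $(2eM)^mn_{\ell+1}(O)$ respectively. Sum over $m\ge1$. ∎

**The spectator site.** Given $i$, we sometimes adjoin a non-interacting copy $o$ of $i$, with $\varphi_o=\varphi_i$, and tensor all states with $\varphi_o$. Let $F$ be the swap of $i$ and $o$. It commutes with $\varphi$. Hence $N_4(F)\le C$ in every dimension, and $n_4(F)$ is supported on $\{i,o\}$. Every state of the original system satisfies $\rho^i=E_o^*(F\rho F)$.

**Lemma 2.2.** We have $e^{-C\varepsilon}\sigma\le\sigma^i\le e^{C\varepsilon}\sigma$. The operator $w_i=(\sigma^i)^{-1}\sigma$ satisfies
$$N_3(w_i-1)\le C\varepsilon,\qquad n_3(w_i)_j\le K_{ij}.\tag{5}$$

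*Proof.* Lemma 2.1 gives $\|\alpha_{1/2}F\|\le1+C\varepsilon$, so $F\sigma F\le e^{C\varepsilon}\sigma$. Conjugating by $F$ gives the reverse bound. Now apply $E_o^*$.

Since $F\sigma F=\sigma\alpha_1(F)F$, (3) gives
$$w_i^{-1}=1+E_o\big((\alpha_1F-F)F\big).\tag{6}$$
By Lemma 2.1 and (4), $w_i^{-1}$ satisfies (5). By the Neumann series and (4), so does $w_i$. ∎

Define the **currents** $J_k=\rho-\rho^kw_k$. They are linear in $\rho$ and vanish at $\rho=\sigma$.

**Lemma 2.3.** For every set of sites $S$ and operator $O$, there are $O_0\in\mathcal M_{S^c}$ and $O_k$ $(k\in S)$, independent of $\rho$, such that
$$E_S^*(\rho O)=\rho^SO_0+\sum_{k\in S}E_S^*(J_kO_k).$$
They satisfy $N_3(O_k)=n_3(O_k)_k$ for $k\in S$, and
$$N_3(O_0)\le2N_3(O),\qquad n_3(O_0)+\sum_{k\in S} n_3(O_k)\le(1+K)n_3(O).$$

*Proof.* Order $S$. Split any operator as $Y=Y_0+\sum_{k\in S}Y_k$. Here $Y_0$ collects the $\Pi_XY$ with $X\cap S=\emptyset$, and $Y_k$ those with $\min(X\cap S)=k$. Since $E_kY_k=0$, we may define
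$$TY=\sum_kE_k(w_kY_k)=\sum_kE_k((w_k-1)Y_k).$$
By (4), (5) and $N_3(Y_k)\le n_3(Y)_k$, we have $N_3(TY)\le\frac12N_3(Y)$ and $n_3(TY)\le Kn_3(Y)$.

Let $O_0,O_k$ be the pieces of $(1-T)^{-1}O$. The bounds follow, and
$$O=O_0+\sum_k\big(O_k-E_k(w_kO_k)\big).$$
By (3), $E_k^*\big(\rho\,(O_k-E_k(w_kO_k))\big)=E_k^*(J_kO_k)$. Since $E_S^*=E_S^*E_k^*$, the identity follows. ∎

For $i\in A$, write $B=\Lambda\setminus A$ and $S=B\cup\{i\}$. The marginal versions of $w_i$ and $J_i$ are
$$w_{i|A}=(\sigma^S)^{-1}\sigma^B\in\mathcal M_A,\qquad J_{i|A}=\rho^B-\rho^Sw_{i|A}.$$

**Lemma 2.4.** The operator $w_{i|A}$ satisfies (5). Adjoin the spectator $o$ for $i$, and let $\Phi=E^*_{B\cup\{o\}}$. Then
$$\Delta:=J_{i|A}-E_B^*J_i=\Phi\big(F\rho F(w_i-w_{i|A})\big)=\sum_{k\in S}\Phi(FJ_kO_kF),\tag{7}$$
where $N_3(O_k)\le K_{ik}$, and $\sum_kn_3(O_k)_j\le K_{ij}$ for $j\ne o$.

*Proof.* Let $v=w_i-1$, and apply Lemma 2.3 to $O=FvF$. We have $N_3(O)\le C\varepsilon$ and $n_3(O)_j\le K_{ij}$ for $j\ne o$. This gives the bounds on $O_k$.

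Conjugate the identity of Lemma 2.3 by $F$. Since $FE_S^*(\cdot)F=\Phi(F\cdot F)$ and $F\rho^SF=\rho^S$, we get
$$E_B^*(\rho^iv)=\Phi(F\rho Fv)=\rho^Sv'+\sum_k\Phi(FJ_kO_kF),\qquad v'=FO_0F\in\mathcal M_A.$$
At $\rho=\sigma$ this reads $\sigma^B-\sigma^S=\sigma^Sv'$, so $v'=w_{i|A}-1$. The bounds on $O_0$ now give (5) for $w_{i|A}$; for $j=i$ use $n_3(v')_i\le N_3(v')\le C\varepsilon$. Finally, $\Delta=E_B^*(\rho^iv)-\rho^Sv'$ and $\rho^Sv'=\Phi(F\rho Fv')$. ∎

## 3. Relative entropy and a Young function

All states in this section are arbitrary faithful states. For $s>0$ let
$$\|U\|^2_{\omega,\rho;s}=\|U\rho^{1/2}\|_2^2+s\|\omega^{1/2}U\|_2^2.$$
Let $J_{ab}$ be the matrix entries between eigenbases of $\omega$ and $\rho$, with eigenvalues $p_a$ and $q_b$. The dual norm, which we denote $|\cdot|_{\omega,\rho;s}$, is given by $|J|^2_{\omega,\rho;s}=\sum_{a,b}|J_{ab}|^2/(q_b+sp_a)$. By Cauchy–Schwarz,
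$$|Y\rho+s\omega Y'|^2_{\omega,\rho;s}\le\|Y\rho^{1/2}\|_2^2+s\|\omega^{1/2}Y'\|_2^2,\tag{8}$$
with equality when $Y=Y'$.

Let $x_s=x_s(\rho,\sigma)$ minimize $f_s(x)=\|(1-x)\rho^{1/2}\|_2^2+s\|\sigma^{1/2}x\|_2^2$. It is the unique solution of
$$(1-x_s)\rho=s\sigma x_s.\tag{9}$$
In eigenbases of $\sigma$ and $\rho$, we have $(x_s)_{ab}=\langle a|b\rangle q_b/(q_b+sp_a)$ and $\min f_s=\sum|\langle a|b\rangle|^2sp_aq_b/(q_b+sp_a)$. Integration gives Kosaki's formula
$$D(\rho\|\sigma)=\int_0^\infty\Big(\frac s{1+s}-\min f_s\Big)\frac{ds}s.\tag{10}$$

With $\mu(ds)=s(1+s)^{-2}ds$ on $(0,\infty)$, define the norm
$$|J|^2_{\omega,\rho}=\int|J|^2_{\omega,\rho;s}\,\mu(ds).$$
Since $\int s^{-1}\mu(ds)=1$, (8) gives
$$|\omega^{1/2}\xi|_{\omega,\rho}\le\|\xi\|_2.\tag{11}$$

**Lemma 3.1.** For all $\omega,\tau,\rho$ and $J$,
$$\int_0^\infty\big|(1-x_s(\omega,\tau))J\big|^2_{\tau,\rho;s}\,\frac{ds}s=|J|^2_{\omega,\rho}.$$

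*Proof.* If $\langle e|\tau=\lambda\langle e|$, then (9) gives $\langle e|(1-x_s)=\langle e|\,r(\omega+r)^{-1}$ with $r=s\lambda$. Change variables from $s$ to $r$ separately for each vector $e$ of an eigenbasis of $\tau$. The left side becomes
$$\int_0^\infty\|r(\omega+r)^{-1}J(\rho+r)^{-1/2}\|_2^2\frac{dr}r=\sum_{a,b}|J_{ab}|^2\int_0^\infty\frac{r\,dr}{(p_a+r)^2(q_b+r)}.$$
Now substitute $r=sp_a$. ∎

For a measurable family of matrices $U=(U_s)$, put
$$\operatorname{row}U=\int sU_sU_s^*\,\mu(ds),\qquad\operatorname{col}U=\int U_s^*U_s\,\mu(ds).$$
Call $U$ *admissible* if $\operatorname{row}U\le1$ and $\operatorname{col}U\le1$. Our Young function equals $\operatorname{Tr}\omega\operatorname{row}U+\operatorname{Tr}\rho\operatorname{col}U$ on admissible families, and $+\infty$ elsewhere. Its conjugate is
$$\Psi_{\omega,\rho}(J)=\sup_{U\text{ admissible}}\Big\{2\operatorname{Re}\int\operatorname{Tr}U_s^*J\,\mu(ds)-\operatorname{Tr}\omega\operatorname{row}U-\operatorname{Tr}\rho\operatorname{col}U\Big\}.$$
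The unrestricted supremum is $|J|^2_{\omega,\rho}$. Thus $\Psi$ is convex and $0\le\Psi(J)\le|J|^2$. We omit subscripts when they are all $\omega,\rho$.

**Lemma 3.2.** Let $m\ge1$.

(a) If $\sum|\theta_k|\le m$, then $\Psi(\sum\theta_kY_k)\le m\sum|\theta_k|\Psi(Y_k)$.

(b) $\Psi$ and $|\cdot|$ do not increase when one channel is applied to $\omega$, $\rho$ and $J$. They are invariant under $(\omega,\rho,J)\mapsto(u\omega u^*,v\rho v^*,uJv^*)$ for unitaries $u,v$.

(c) If $J=\omega^{1/2}T\rho^{1/2}+J'$ with $\|T\|\le m$, then $|J|^2\le4m\Psi(J)+6m|J'|^2$.

(d) *(Change of base.)* Suppose that $\|P\|,\|Q\|\le m$ and that, for all $0\le Y\le1$,
$$\operatorname{Tr}P\omega'P^*Y\le m^2\operatorname{Tr}\omega Y+\delta,\qquad\operatorname{Tr}Q^*\rho QY\le m^2\operatorname{Tr}\rho Y+\delta.$$
Then $\Psi_{\omega,\rho}(PJQ)\le m^4\Psi_{\omega',\rho}(J)+2\delta$.

*Proof.* (a) Replacing $U$ by $U/m$ shows that $\Psi(mJ)\le m^2\Psi(J)$. Combine this with convexity, phase invariance and $\Psi(0)=0$.

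(b) Apply the adjoint channel to $U$ and use the Kadison–Schwarz inequality. For the second claim, replace $U$ by $uUv^*$.

(c) Let $J^\flat=\omega^{1/2}T\rho^{1/2}$. The unrestricted optimizer for $J^\flat$ is $(U_s)_{ab}=J^\flat_{ab}/(q_b+sp_a)$. Since $\int e^{itx}\operatorname{sech}(\pi t)\,dt=\operatorname{sech}(x/2)$,
$$s^{1/2}U_s=\int_{\mathbb R}s^{it}\,\frac{\omega^{it}T\rho^{-it}}{2\cosh\pi t}\,dt.$$
Hence $\|U_s\|\le\|T\|/(2\sqrt s)$ and $\operatorname{col}U\le\|T\|^2/4$. By $\mu(ds)\le ds/s$ and Plancherel's theorem in $\log s$,
$$\operatorname{row}U\le2\pi\int_{\mathbb R}\frac{\omega^{it}TT^*\omega^{-it}}{4\cosh^2\pi t}\,dt\le\|T\|^2.$$
So $U/m$ is admissible, and
$$|J^\flat|^2=m^2\Psi(J^\flat/m)\le m\Psi(J^\flat)\le2m\big(\Psi(J)+|J'|^2\big).$$
Finally, $|J|^2\le2|J^\flat|^2+2|J'|^2$.

(d) Let $U$ be admissible, and put $U'=m^{-2}P^*UQ^*$. Then $\operatorname{row}U'\le m^{-2}P^*(\operatorname{row}U)P$ and $\operatorname{col}U'\le m^{-2}Q(\operatorname{col}U)Q^*$. So $U'$ is admissible, and its Young function at $(\omega',\rho)$ exceeds that of $U$ at $(\omega,\rho)$ by at most $2\delta$. The pairing of $U$ with $PJQ$ equals that of $U'$ with $m^2J$. Therefore $\Psi_{\omega,\rho}(PJQ)\le\Psi_{\omega',\rho}(m^2J)+2\delta$. Apply (a). ∎

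## 4. Local estimates

Return to the Gibbs state $\sigma$, and fix a faithful $\rho$. The operator $x_s^i=x_s(\rho^i,\sigma^i)$ lies in $\mathcal M_{i^c}$ and minimizes $f_s$ there. Since $f_s$ is quadratic, (10) gives
$$D_i=\int_0^\infty\|x_s-x_s^i\|^2_{\sigma,\rho;s}\frac{ds}s.\tag{12}$$
Define the Hilbert seminorms $\operatorname{osc}_j(y)=\min_{y'\in\mathcal M_{j^c}}\|\sigma^{1/2}(y-y')\|_2$. By (12),
$$h_j:=\int_0^\infty\operatorname{osc}_j(x_s)^2\,ds\le D_j.$$
Write $\mathbf D=(D_j)_j$, $\bar{\mathbf D}=(1+K)\mathbf D$ and $\bar h=(1+K)h$, with the usual convention on $K$.

**Lemma 4.1.** For all operators $O,y$,
$$\|\sigma^{1/2}[O,y]\|_2\le2\sum_jn_1(O)_j\operatorname{osc}_j(y).$$
This remains true with any $\sigma^B$ in place of $\sigma$, including in the definition of $\operatorname{osc}_j$.

*Proof.* We may assume $O=\Pi_XO$. Let $\tau=\sigma^X$. The $E_j$, $j\in X$, are commuting orthogonal projections for the norm $\|\tau^{1/2}\cdot\|_2$. Since $[O,y]=[O,y-E_Xy]$,
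$$\|\tau^{1/2}[O,y]\|_2\le2[O]_1\|\tau^{1/2}(y-E_Xy)\|_2\le2[O]_1\sum_{j\in X}\|\tau^{1/2}(y-E_jy)\|_2.$$
The last norms are the distances from $y$ to the $\mathcal M_{j^c}$. By Lemma 2.2, replacing $\tau$ by $\sigma$ on both sides costs a factor $e^{C\varepsilon|X|}\le3^{|X|}$. The order bounds in Lemma 2.2 persist under $E_B^*$, so the proof also applies to $\sigma^B$. ∎

Put $d_{i|A}=D_{i|A}^{1/2}$ and $G_{i|A}=|J_{i|A}|_{\rho^S,\rho^B}$. For $A=\Lambda$ these are $d_i=D_i^{1/2}$ and $G_i=|J_i|_{\rho^i,\rho}$.

**Lemma 4.2.** For $i\in A$, we have $|d_{i|A}-G_{i|A}|\le\sum_{j\in A}K_{ij}d_{j|A}$.

*Proof.* First let $A=\Lambda$. Equation (9), for both $x_s$ and $x_s^i$, gives
$$(x_s-x_s^i)\rho+s\sigma(x_s-x_s^i)=(1-x_s^i)\rho-s\sigma^iw_ix_s^i=(1-x_s^i)J_i-s\sigma^i[w_i,x_s^i].$$
Take the norm $\big(\int|\cdot|^2_{\sigma^i,\rho;s}\,ds/s\big)^{1/2}$. By (8), (12) and Lemma 2.2, the left side has norm between $e^{-C\varepsilon}d_i$ and $e^{C\varepsilon}d_i$. By Lemma 3.1, the first term on the right has norm $G_i$.

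For the last term, use $\operatorname{osc}_j(x_s^i)\le\|\sigma^{1/2}(x_s^i-x_s)\|_2+\operatorname{osc}_j(x_s)$. By (8), Lemma 4.1, (5) and (12), its norm is at most
$$C\sum_jK_{ij}(d_i+d_j)\le(Kd)_i.$$
This proves the case $A=\Lambda$. In general, run the same argument for $(\rho^B,\sigma^B,w_{i|A})$, using Lemma 2.4. ∎

In particular, $G_k^2\le C\bar{\mathbf D}_k$.

**Lemma 4.3.** For every $O$ there are $T,\xi$ with
$$O\rho^{1/2}=\rho^{1/2}T+\xi,\qquad\|T\|\le2N_3(O),\qquad\|\xi\|_2^2\le CN_3(O)\;n_3(O)\cdot\bar h.$$

*Proof.* Let $z=\frac12+it$ and $\psi_t=\sigma^{-z}\rho^z$. Computing entries gives
$$\int_0^\infty x_ss^{z-1}ds=\frac\pi{\cosh\pi t}\,\psi_t.$$
Plancherel's theorem for the Mellin transform then gives $\int_0^{1/2}\operatorname{osc}_j(\psi_t)^2dt\le Ch_j$. Also
$$O\rho^z-\rho^z\alpha_z(O)=\sigma^z[\alpha_zO,\psi_t].$$
For $0\le t\le\frac12$, Lemmas 4.1 and 2.1 and Cauchy–Schwarz bound its squared Hilbert–Schmidt norm by
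$$8N_3(O)\sum_j\big((1+K)n_3(O)\big)_j\operatorname{osc}_j(\psi_t)^2.$$
Choose $t\in[0,\frac12]$ where this is at most its average. Multiply the identity on the right by $\rho^{-it}$, and take $T=\rho^{it}\alpha_z(O)\rho^{-it}$. ∎

For $0\le Y\le1$, the lemma gives
$$\operatorname{Tr}O\rho O^*Y\le8N_3(O)^2\operatorname{Tr}\rho Y+CN_3(O)\,n_3(O)\cdot\bar h.\tag{13}$$
By Lemma 3.2(d), for any faithful $\omega$ and any $Q$ with $N_3(Q)\le C$,
$$\Psi_{\omega,\rho}(JQ)\le C\Psi_{\omega,\rho}(J)+C\,n_3(Q)\cdot\bar h.\tag{14}$$

## 5. Proof of Theorem 1

The case $\varepsilon=0$ is strong subadditivity, so let $\varepsilon>0$. By continuity we may take $\rho$ faithful. Fix $i\in A$ and adjoin the spectator $o$. Then $D_o=\bar h_o=0$, and the other $D_j$ and $G_j$ are unchanged. We estimate $\Delta$ using both expressions in (7).

**Step 1: a bound on $\Psi$.** Let $\theta_k=N_3(O_k)\le K_{ik}$ and $Q_k=O_kF/\theta_k$, omitting zero terms. Then $\sum_k\theta_k\le C\varepsilon$ and $N_3(Q_k)\le C$. For $k\in S$ we have $\Phi(F\rho^kF)=\rho^S$, and $\Phi(\rho)=\rho^B$. Lemma 3.2(a,b) and (14) give
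$$\begin{aligned}\Psi_{\rho^S,\rho^B}(\Delta/\varepsilon)&\le\frac C\varepsilon\sum_k\theta_k\Psi_{\rho^k,\rho}(J_kQ_k)\\&\le\frac C\varepsilon\sum_k\big(\theta_kG_k^2+n_3(O_k)\cdot\bar h+\theta_k\bar h_i\big)\le\frac{(K\mathbf D)_i}\varepsilon.\end{aligned}$$

**Step 2: from $\Psi$ to the norm.** Let $Q=F(w_i-w_{i|A})/\varepsilon$. Then $N_3(Q)\le C$, and $n_3(Q)_j\le K_{ij}/\varepsilon$ for $j\ne o$. Lemma 4.3, applied to $Q^*$, gives
$$\rho^{1/2}Q=T\rho^{1/2}+\xi,\qquad\|T\|\le C,\qquad\|\xi\|_2^2\le(K\mathbf D)_i/\varepsilon.$$
With $\omega=F\rho F$, we have $\Phi(\omega)=\rho^S$ and
$$\Delta/\varepsilon=\Phi(\omega^{1/2}FT\rho^{1/2})+\Phi(\omega^{1/2}F\xi).$$
A matrix $Y$ has the form $\omega^{1/2}T'\rho^{1/2}$ with $\|T'\|\le m$ if and only if
$$\begin{pmatrix}m\omega&Y\\Y^*&m\rho\end{pmatrix}\ge0.$$
Since $\Phi$ is completely positive, the first term equals $(\rho^S)^{1/2}T'(\rho^B)^{1/2}$ with $\|T'\|\le C$. The second has $|\cdot|_{\rho^S,\rho^B}$-norm at most $\|\xi\|_2$, by Lemma 3.2(b) and (11). Lemma 3.2(c) and Step 1 now give
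$$|\Delta|^2_{\rho^S,\rho^B}\le\varepsilon(K\mathbf D)_i.$$

**Step 3: conclusion.** By Lemma 3.2(b), $G_{i|A}\le G_i+|\Delta|_{\rho^S,\rho^B}$. Applying Lemma 4.2 to both $A$ and $\Lambda$, and using (2), we get
$$d_{i|A}\le d_i+\sqrt{\varepsilon(K\mathbf D)_i}+\sum_{j\in A}K_{ij}d_{j|A}\qquad(i\in A).$$
Iterating this system of inequalities and using (2) again gives $d_{i|A}\le d_i+\sqrt{\varepsilon(K\mathbf D)_i}$. The inequality $(a+b)^2\le(1+\varepsilon)a^2+(1+\varepsilon^{-1})b^2$ now yields (1).

For complete (AT), adjoin $R$ as a non-interacting site with any faithful $\varphi_R$. The $D_i$, $i\in\Lambda$, do not depend on this choice. Write $\Lambda=\{1,\dots,n\}$. By telescoping,
$$D(\rho\|\sigma\otimes\rho_R)=D(\rho\|\sigma\otimes\varphi_R)-D(\rho_R\|\varphi_R)=\sum_{i=1}^nD_{i|\{1,\dots,i\}\cup R}.$$
Apply (1). We have $K^\circ_{iR}=0$, and the column sums of $K^\circ$ are at most $4C_0\varepsilon$. ∎

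## 6. Proof of Theorem 2

Adjoin $R$ as a site with $\varphi_R$ maximally mixed. Write $\sigma$ for $\sigma\otimes\varphi_R$ and $\mathcal L$ for $\mathcal L\otimes\mathrm{id}_R$. Sums over sites exclude $R$. Put
$$\mathrm{EP}=-\operatorname{Tr}\mathcal L(\rho)(\log\rho-\log\sigma),\qquad\Sigma(\rho)=\sum_iD_i.$$
Since $\rho_R$ is conserved, Grönwall's inequality and continuity reduce the theorem to $\mathrm{EP}\ge\kappa D(\rho\|\sigma_\Lambda\otimes\rho_R)$ for faithful $\rho$.

For (a), let $\rho'=\mathcal R_i(\operatorname{Tr}_i\rho)$. Site $i$ contributes $D(\rho\|\sigma)-D(\rho'\|\sigma)+D(\rho'\|\rho)$ to $\mathrm{EP}$. By data processing this is at least $D_i$. Apply Theorem 1.

We turn to (b). Now $\alpha^0_z=\mathrm{id}$ and $E_i(Y)=E_i^*(Y)=\frac14\sum_{u\in\mathcal P_i}uYu$, where $\mathcal P_i$ consists of the identity and the three Pauli matrices at $i$. The sum $\sum_u$ runs over all $i$ and all $u\in\mathcal P_i$. The identity contributes zero to the forms below.

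**Step 1: entropy production.** If a Lindbladian fixes $\sigma$ and has jump operators $L_a$, then
$$\mathrm{EP}=\sum_a\mathcal I(L_a),\qquad\mathcal I(L)=\int_0^\infty\|[L,x_s]\rho^{1/2}\|_2^2\frac{ds}s+\mathcal H(L^*),\tag{15}$$
where $\mathcal H(O)=\int_0^\infty\|\sigma^{1/2}[O,x_s]\|_2^2\,ds$. The sum over $a$ may be an integral.

To see this, put $y_s=1-x_s$ and differentiate (10) in the direction $\mathcal L\rho$. The derivative of $\min f_s$ is $\operatorname{Tr}(\mathcal L\rho)y_s^*y_s$. It is $O(\min(s^2,s^{-1}))$, locally uniformly in $\rho$, so we may differentiate under the integral. Since $\mathcal L\sigma=0$,
$$\mathrm{EP}=\int_0^\infty\big(\operatorname{Tr}\rho\,\mathcal L^\dagger(y_s^*y_s)+s\operatorname{Tr}\sigma\,\mathcal L^\dagger(x_sx_s^*)\big)\frac{ds}s.$$
Apply the identity
$$\mathcal L^\dagger(y^*y)=\mathcal L^\dagger(y)^*y+y^*\mathcal L^\dagger(y)+\sum_a[L_a,y]^*[L_a,y]$$
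to $y_s$ and $x_s^*$. The terms without commutators form the derivative of $f_s$ at its minimizer in the direction $\mathcal L^\dagger x_s$, which is zero. This proves (15).

**Step 2: a functional comparable to $\Sigma$.** Write $\Psi=\Psi_{\rho,\rho}$, and define
$$\mathcal J(O)=O\rho-\rho\,\alpha_1(O),\qquad\mathcal N(O)=\Psi(\mathcal J(O))+\mathcal H(O).$$
The functional $\mathcal N$ is convex and obeys Lemma 3.2(a). We claim
$$\mathcal N(O)\le C\,n_6(O)\cdot\bar{\mathbf D}\quad\text{if }N_6(O)\le C,\tag{16}$$
$$\Sigma(\rho)\le C\sum_u\mathcal N(u).\tag{17}$$

By (13), Lemma 3.2(d) and $\rho\le4\rho^k$, we have, for $N_3(P),N_3(Q)\le C$,
$$\begin{gathered}\Psi(PJQ)\le C\Psi(J)+C\big(n_3(P)+n_3(Q)\big)\cdot\bar h,\\ \Psi(J)\le C\Psi_{\rho^k,\rho}(J)+C\bar h_k,\qquad\Psi_{\rho^k,\rho}(J)\le C\Psi(J).\end{gathered}\tag{18}$$

*Proof of (16).* We have $\mathcal J(OO')=O\mathcal J(O')+\mathcal J(O)\alpha_1(O')$. For $u\in\mathcal P_k$ we have $\mathcal J(u)=uJ_k-J_k\alpha_1(u)$, because $\rho^kw_k\in\mathcal M_{k^c}\,\sigma$.

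Hence, for a Pauli string $P$ with support $X$, $\mathcal J(P)$ is a sum of $2|X|$ terms $\pm P'J_k\alpha_1(P'')$. Here $k\in X$, and $P',P''$ are complementary substrings. By Lemma 2.1 and (18), each term equals $2\cdot3^{4|X|}Y$ for a matrix $Y$ with $\Psi(Y)\le C\sum_{j\in X}\bar{\mathbf D}_j$.

There are $3^{|X|}$ strings with support $X$, and their coefficients in $O$ have modulus at most $\|\Pi_XO\|$. The total weight attached to $X$ is therefore at most $4\cdot3^{6|X|}\|\Pi_XO\|$. Lemma 3.2(a) gives the bound on $\Psi(\mathcal J(O))$. Lemma 4.1 gives $\mathcal H(O)\le4N_2(O)\,n_1(O)\cdot h$, which completes (16).

*Proof of (17).* Since $x_s-E_ix_s=\frac14\sum_{u\in\mathcal P_i}u[u,x_s]$ and $u\sigma u\le4\sigma^i\le C\sigma$,
$$h_i\le C\sum_{u\in\mathcal P_i}\mathcal H(u).\tag{19}$$
Let $Y=\frac14\sum_{u\in\mathcal P_i}u\mathcal J(u)=\rho-E_i(\rho\sigma^{-1})\sigma$. The map $Z\mapsto Z-E_i(Z)w_i$ annihilates $\mathcal M_{i^c}\,\sigma$, so $J_i=Y-E_i(Y)w_i$. By (18) and (5),
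$$\Psi_{\rho^i,\rho}(J_i)\le C\sum_{u\in\mathcal P_i}\Psi(\mathcal J(u))+C\bar h_i.$$
Next, write
$$J_i=\rho-\tfrac14\sum_{u\in\mathcal P_i}(u\rho^{1/2})(\rho^{1/2}uw_i).$$
We have $\|(\rho^i)^{-1/2}u\rho^{1/2}\|\le2$. Applying Lemma 4.3 to $(uw_i)^*$ gives $J_i=(\rho^i)^{1/2}(T\rho^{1/2}+\xi)$, with $\|T\|\le C$ and $\|\xi\|_2^2\le C\bar h_i$. By Lemma 3.2(c) and (11), $G_i^2\le C\Psi_{\rho^i,\rho}(J_i)+C\bar h_i$. Lemma 4.2 gives $\Sigma\le4\sum_iG_i^2$. Summing over $i$ and using (19) proves (17).

**Step 3: time evolution.** Let $\rho_t=\sigma^{it}\rho\sigma^{-it}$. Showing the dependence on the state by a subscript, unitary covariance gives
$$\mathcal N_\rho(\alpha_{it}O)=\mathcal N_{\rho_t}(O),\qquad\mathcal I_\rho(\alpha_{it}O)=\mathcal I_{\rho_t}(O).$$
For $|t|\le1$, (17), (16) and Lemma 2.1 give $\Sigma(\rho_t)\le C\sum_u\mathcal N_\rho(\alpha_{it}u)\le C\Sigma(\rho)$. By iteration, $\Sigma(\rho_t)\le C^{1+|t|}\Sigma(\rho)$ for all real $t$. For $|\zeta|\le1$, (16) and Lemma 2.1 then give
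$$\sum_u\mathcal N_\rho\big(\alpha_{it}(\alpha_\zeta u-u)\big)\le C^{1+|t|}\,\varepsilon\,\Sigma(\rho).\tag{20}$$

Let $g$ be the centred Gaussian density of variance $1/3$, and put
$$\tilde u=\int g(t)\alpha_{it}(u)\,dt=\sum_\nu e^{-\nu^2/6}u_\nu=\tilde u^*.$$
For $a\in\{0,1\}$ and $m=\lceil|t|\rceil$,
$$\alpha_{a+it}u-u=\alpha_{it}(\alpha_au-u)+\sum_{l=0}^{m-1}\alpha_{ilt/m}(\alpha_{it/m}u-u).$$
Since $\int g(t)(|t|+2)^2C^{|t|}dt<\infty$, (20), Lemma 3.2(a) and Jensen's inequality give
$$\sum_u\mathcal N(\alpha_a\tilde u-u)\le C\varepsilon\Sigma(\rho)\qquad(a=0,1).\tag{21}$$

**Step 4: conclusion.** From (9),
$$(1-x_s)\mathcal J(O)=[O,x_s]\rho+s\sigma[\alpha_1O,x_s].$$
Lemma 3.1 and (8) therefore give
$$\mathcal N(\tilde u)\le\mathcal I(\tilde u)+\mathcal H(\alpha_1\tilde u)\le4\mathcal I(\tilde u)+3\mathcal N(\tilde u-u)+3\mathcal N(\alpha_1\tilde u-u).$$
Also $\mathcal N(u)\le2\mathcal N(\tilde u)+2\mathcal N(\tilde u-u)$. By (17) and (21), $\Sigma\le C\sum_u\mathcal I(\tilde u)+C\varepsilon\Sigma$. Absorb the last term and apply Theorem 1:
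$$D(\rho\|\sigma_\Lambda\otimes\rho_R)\le C\sum_u\mathcal I(\tilde u).\tag{22}$$

For the CKG generators, let $L_u(\lambda)=\sum_\nu e^{-(\lambda-\nu)^2/4}u_\nu$. Then $\tilde u$ is a fixed multiple of $\int e^{-\lambda^2/2}L_u(\lambda)\,d\lambda$. For both weights, $\int e^{-\lambda^2}\gamma(\lambda)^{-1}d\lambda<\infty$. Since $\mathcal I$ is a positive quadratic form, Cauchy–Schwarz and (15) give $\sum_u\mathcal I(\tilde u)\le C\,\mathrm{EP}$.

For the Davies generators, apply (22) to $\rho_t$, which leaves the left side unchanged. The long-time average of $\mathcal I_\rho(\alpha_{it}\tilde u)$ is $\sum_\nu e^{-\nu^2/3}\mathcal I(u_\nu)$. Since $e^{-\nu^2/3}\le C\gamma(\nu)$, (15) finishes the proof. ∎

## 7. Proof of Corollary 3

Delete from $V$ all terms that meet $A_3$, and mark the resulting objects with a tilde. Since $\tilde M\le M$, all preceding estimates hold for $\tilde\sigma$ with the matrices $K$ built from $M$. Put $b_j=\sum_{k\in A_3}K_{jk}$, with the usual convention on $K$.

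For the swap $F$ at site $j$, Duhamel's formula reads
$$\alpha_1F-\tilde\alpha_1F=\int_0^1\alpha_t\big([V-\tilde V,\tilde\alpha_{1-t}F]\big)\,dt.$$
As in Lemma 2.1, $N_2([V-\tilde V,O])\le2\sum_{k\in A_3}(Wn_2(O))_k$. That lemma therefore bounds the operator norm of the integral by $b_j$. By (5) and (6), $\|w_j-\tilde w_j\|\le b_j$.

Now consider the pair $(\sigma,\tilde\sigma)$ in place of $(\rho,\sigma)$. Its current at $j$ is $\sigma^j(w_j-\tilde w_j)$, so $G_j\le b_j$ by (11). Iterating Lemma 4.2 gives $d_j\le b_j\le1$, hence $D_j\le b_j$.

Let $\mathcal D(X)=D(\sigma_X\|\tilde\sigma_X)$. Since $\tilde\sigma=\tilde\sigma_{\Lambda\setminus A_3}\otimes\varphi_{A_3}$,
$$I(A_1:A_3|A_2)_\sigma=\big[\mathcal D(A_1A_2A_3)-\mathcal D(A_2A_3)\big]-\big[\mathcal D(A_1A_2)-\mathcal D(A_2)\big].$$
The second bracket is nonnegative. The first telescopes into one term $D_{i|A}$ for each $i\in A_1$. By (1), it is at most $\sum_{i\in A_1}b_i$. ∎

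For example, suppose that a metric $\delta$ on $\Lambda$ satisfies $\max_i\sum_jW_{ij}e^{\delta(i,j)}\le\varepsilon_0$. Then $\sum_kK^\circ_{ik}e^{\delta(i,k)}\le1$, and so
$$I(A_1:A_3|A_2)_\sigma\le\min(|A_1|,|A_3|)\,e^{-\delta(A_1,A_3)}.$$
The choice $\delta=p\log(1+\mathrm{dist})$ covers power-law interactions.
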